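\documentclass{amsart}
\usepackage{times,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand\avg{{\mathsf E}}
\newcommand\CC{{\mathbb C}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Random phases and pseudorandom unitaries]
{Random phases and coherence conditions for pseudorandom unitaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ji, Liu, and Song conjectured that a constant number of rounds, each formed of a Hadamard
transform and a diagonal matrix of pseudorandom phases, gives a pseudorandom unitary. We prove this
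conjecture: three rounds suffice, and two do not. Fourteen rounds also withstand queries to the
inverse, the transpose, and the complex conjugate. The last claim is a special case of a bound for an
arbitrary $N\times N$ unitary matrix $U$ in terms of its coherence $\mu=\max|U_{yx}|$ and the second
singular value $\theta$ of the matrix $(|U_{yx}|^2)$. Placing $L$ copies of $U$ between independent
random diagonal matrices gives a strong $t$-design with relative error
$2tN^3(\theta+7\sqrt{t\mu})^L$, whenever this number is at most one. For Hadamard matrices, a bounded
number of rounds therefore serves all $t\le N^{1/2-a}$, where $a>0$ is fixed. This yields strong
relative-error $t$-designs on $n$ qubits of depth $O(\log nt)$.
\end{abstract}
\maketitle

\section{Introduction}
Many tasks in quantum information and in signal processing call for a random unitary matrix that
behaves like a Haar-distributed one but is cheap to apply. A natural candidate is the product
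\begin{equation}\label{eq:W}
  W=D_LU_LD_{L-1}\cdots D_1U_1D_0,
\end{equation}
where $U_1,\dots,U_L$ are fixed $N\times N$ unitary matrices and $D_0,\dots,D_L$ are diagonal matrices
whose entries are independent and uniform on the unit circle. In the {\em real case} the $U_l$ are
orthogonal and the diagonal entries are uniform signs. Real products of this kind serve as fast
substitutes for random rotations \cite{and15}.

In the paper that introduced pseudorandom unitaries, Ji, Liu, and Song \cite{jls18} proposed the
following construction. Let $N=2^n$, let $H$ be the Walsh--Hadamard matrix, and let
$f_k:\{0,1\}^n\to{\mathbb Z}_N$ be a quantum-secure pseudorandom function with key $k$. Put
\begin{equation}\label{eq:JLS}
  T_{k_r}H\cdots T_{k_2}HT_{k_1}H,\qquad T_k=\diag\big(e^{2\pi i f_k(x)/N}\big),
\end{equation}
with independent keys. They conjectured that for some constant $r$, no efficient quantum algorithm can
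tell this operator from a Haar unitary. The purpose of this paper is to prove the conjecture and to
find out which properties of $H$ are responsible for it.

\subsection{Properties of random unitaries}
We write $\cG$ for the group $U(N)$, or for $O(N)$ in the real case, and $\cT$ for its subgroup of
diagonal matrices. Integrals over $\cG$ are taken with respect to the Haar probability measure.
The spectral and trace norms are denoted by $\|\cdot\|$ and $\|\cdot\|_1$, and $[N]=\{1,\dots,N\}$.

\subsubsection{Pseudorandom unitaries and designs}
The {\em advantage} of a quantum algorithm against a random unitary $W$ is the absolute difference
between its acceptance probabilities with the oracle $W$ and with a Haar oracle. Queries may be adaptive,
and the workspace is arbitrary. An efficiently computable keyed family is a {\em pseudorandom unitary}
(PRU) if every polynomial-time algorithm has negligible advantage. We call it a {\em strong} PRU if this
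remains true when the algorithm can query $W,W^\ast,W^T,\overline W$ and their controlled versions.

\begin{definition}\label{def:design}
A random matrix $W\in\cG$ is a strong $(t,\epsilon)$-design if
\begin{equation}\label{eq:design}
  (1-\epsilon)\int_\cG|f|^2\le \avg|f(W)|^2\le(1+\epsilon)\int_\cG|f|^2
\end{equation}
for every polynomial $f$ of total degree at most $t$ in the matrix entries and their conjugates.
\end{definition}
Restricting \eqref{eq:design} to homogeneous polynomials of degree $t$ without conjugates gives the
usual $t$-designs with {\em relative} error \cite{bhh16}. The amplitudes of an algorithm that makes $t$
queries of any of the above kinds are polynomials of degree at most $t$. Hence a strong
$(t,\epsilon)$-design reproduces the probability of every outcome, however rare, within a factor
$1\pm\epsilon$.

The products \eqref{eq:W} were studied by Nakata, Hirche, Morgan, and Winter \cite{nak17a} for $t=2$, and by
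Nakata, Hirche, Koashi, and Winter \cite{nak17b} for matrices of Fourier type and $t$ small compared with
$\log N$. These are the works closest to ours. The second of them bounds the spectral gap of the $t$th moment
operator and obtains $t$-designs after $O(t)$ rounds. The factor $t$ arises because passing from a gap to a
design loses a factor $N^{\Theta(t)}$. A PRU must handle every polynomial $t$ at once, so this approach does
not reach the conjecture.

PRUs were eventually obtained from other ensembles. Security against parallel queries was proved in
\cite{met24,che24}. Ma and Huang \cite{ma25} proved adaptive security, including inverse queries, for products
of a random permutation, random phases, and random Clifford operators. Transposes and conjugates were added in
\cite{sch25b}. Cui, Schuster, Brand\~ao, and Huang \cite{cui25} built designs whose depth is nearly logarithmic
in $t$ when the error is measured by the advantage. For relative error they repeat the construction on the
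order of $t$ times. We know of no earlier proof of the conjecture of \cite{jls18}, and of no earlier
relative-error unitary designs of depth logarithmic in $t$.

\subsubsection{Coherence parameters and graded decay}
Our use of coherence parallels an idea of Barg, Mazumdar, and Wang \cite{bmw13}, who developed Tropp's work on random
subdictionaries \cite{tro08}. They describe a dictionary by two parameters. The behavior of a typical
subdictionary is set by an average of the {\em squared} inner products, while the largest inner product only
controls the fluctuations and may be much larger. We make a similar separation for the two bases
related by a matrix $U\in\cG$. Let $J$ be the $N\times N$ matrix with all entries $1/N$, and put
$$
  \mu(U)=\max_{x,y}|U_{yx}|,\qquad B=(|U_{yx}|^2)_{y,x},\qquad \theta(U)=\|B-J\|.
$$
Always $\mu\ge N^{-1/2}$. A normalized real or complex Hadamard matrix has $\mu=N^{-1/2}$ and $\theta=0$.

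These parameters will control the action of $U$ on tensors. Let $\cH_j=(\CC^N)^{\otimes 2j}$, on which $g\in\cG$
acts by $\pi_j(g)=g^{\otimes j}\otimes\bar g^{\otimes j}$. We view a tensor as a function of a word
$w\in[N]^{2j}$ and refer to the $2j$ positions as {\em slots}. In the complex case, a pair of slots is
{\em admissible} if exactly one of them is among the first $j$. In the real case every pair is admissible.
Contraction over an admissible pair (set the two letters equal and sum) is a $\cG$-equivariant map
$\cH_j\to\cH_{j-1}$. A tensor is {\em traceless} if all these contractions vanish, and {\em balanced} if it is
fixed by $\cT$.

\begin{definition}\label{def:decay}
A matrix $U\in\cG$ has the $(t,\gamma)$-decay property if
$$
  |\ip{\varphi}{\pi_j(U)\psi}|\le\gamma^j\|\varphi\|\,\|\psi\|
$$
for all $1\le j\le t$ and all balanced traceless tensors $\varphi,\psi\in\cH_j$.
\end{definition}
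A spectral gap would give the same bound for every $j$. The exponent $j$ in this definition is what removes the
dependence of the number of rounds on $t$.

\subsection{Contributions of this paper}
In Section \ref{sec:three} we take the Fourier matrix of any finite abelian group and show that three diagonal
matrices limit the advantage of a $t$-query algorithm to $3t^3/N$. The entries of $W$ are governed by a
dictionary of coherence one and small mean square coherence, and an adaptive algorithm turns out to see only a
random subdictionary of it. We also show that two diagonal matrices are not enough, and that three are not
enough against inverse queries.

In Section \ref{sec:design} we prove that the decay property gives strong designs, and in Section
\ref{sec:coh} we derive this property from the two coherence parameters. Together these results give the
following statement, valid in both the complex and the real case.

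\begin{theorem}\label{thm:main}
Suppose that $\mu(U_l)\le\mu$ and $\theta(U_l)\le\theta$ for $l=1,\dots,L$, and that
$$
  \epsilon:=2tN^3\big(\theta+7\sqrt{t\mu}\big)^L\le1 .
$$
Then the product \eqref{eq:W} is a strong $(t,\epsilon)$-design.
\end{theorem}
No algebraic structure is assumed. In Section \ref{sec:ex} we deduce the conjecture of Ji, Liu, and Song and its
strong version, list other matrices to which the theorem applies, and construct designs of logarithmic depth.

\section{Random subdictionaries and forward queries}\label{sec:three}
Let $\Gamma$ be an abelian group of order $N$, let $\chi$ be a symmetric nondegenerate bicharacter of $\Gamma$,
and let $F=N^{-1/2}(\chi(y,x))_{y,x\in\Gamma}$. For $\Gamma={\mathbb Z}_2^n$ we can take $F=H$.

\begin{theorem}\label{thm:three}
Let $W=D_2FD_1FD_0$. Every algorithm that makes $t$ queries to $W$ has advantage at most $3t^3/N$.
\end{theorem}

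Denote the diagonals of $D_0,D_1,D_2$ by $\alpha,\xi,\beta$, and let $\hat\xi=F\xi$. Then
\begin{equation}\label{eq:entries}
  W_{zx}=N^{-1/2}\,\alpha_x\,\beta_z\,\hat\xi_{x+z}.
\end{equation}
Thus, up to phases, the entries of $W$ are the correlations of $\xi$ with the dictionary of $N^2$ unit vectors
$\phi_{xz}=Fe_{x+z}$. Its coherence is $1$ and its mean square coherence is $1/(N+1)$.
Call a sequence $(x_1,z_1),\dots,(x_t,z_t)$ {\em separated} if
\begin{equation}\label{eq:sep}
  x_s+z_s\ne x_i+z_l\qquad\text{for all } s\le t,\ i\le s,\ l<s.
\end{equation}
In other words, $\phi_{x_sz_s}$ is orthogonal to the subdictionary $\{\phi_{x_iz_l}:i\le s,\,l<s\}$. This condition
plays the part of the statistical incoherence condition in \cite{bmw13}. Taking $i=s$ shows that the $z_s$ are
distinct. Let $\cS$ be the family of $t$-sets of pairs that can be ordered into a separated sequence.

An algorithm is given by a unit vector $\Psi_0\in\CC^N\otimes\cK$, unitaries $A_1,\dots,A_t$, and a final
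measurement. For any $N\times N$ matrix $M$, unitary or not, put
$$
  \Psi_s(M)=A_s(M\otimes I)\Psi_{s-1}(M)=\sum_{|R|=s}M^R\psi_R .
$$
Here $R$ runs over multisets of $s$ pairs, $M^R=\prod_{(x,z)\in R}M_{zx}$, and the vectors $\psi_R$ depend only on
the algorithm. For a random matrix $M$ let $\rho(M)=\avg\,\Psi_t(M)\Psi_t(M)^\ast$. Finally, let
$$
  \rho_0=N^{-t}\sum_{R\in\cS}\psi_R\psi_R^\ast,\qquad \eta=\frac1N\sum_{s=1}^t s(s-1)=\frac{t^3-t}{3N}.
$$

We need three lemmas. The first says that almost all the weight of the algorithm is on separated sets. The
recursion in its proof is the one behind the path-recording oracle of Ma and Huang \cite{ma25}, which in turn
builds on \cite{zha19}.

\begin{lemma}\label{lemma:most}
$\tr\rho_0\ge1-\eta$.
\end{lemma}
\begin{proof}
Write $\psi_R=\sum_xe_x\otimes\psi_R(x)$. If $R$ is a set of $s$ pairs with distinct second coordinates, then
$\psi_R=A_s\sum_{(x,z)\in R}e_z\otimes\psi_{R\setminus(x,z)}(x)$, and the terms of this sum are orthogonal. Therefore
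\begin{equation}\label{eq:rec}
  \|\psi_R\|^2=\sum_{(x,z)\in R}\|\psi_{R\setminus(x,z)}(x)\|^2 .
\end{equation}
Consider the following classical process, started at the empty set. In state $R$, choose $x$ with probability
$\|\psi_R(x)\|^2/\|\psi_R\|^2$, and then choose $z$ uniformly. Stop if this $z$ has been used before, and otherwise
add $(x,z)$ to $R$. By \eqref{eq:rec} and induction, the process visits $R$ with probability $N^{-|R|}\|\psi_R\|^2$.

Given the past and $x_s$, at most $s(s-1)$ values of $z_s$ violate \eqref{eq:sep}. So with probability at least
$1-\eta$ the process makes $t$ steps and ends in $\cS$.
\end{proof}

We compare $W$ with two Gaussian matrices. Let $\tilde W$ be obtained from $W$ by replacing $\xi$ with a standard
complex Gaussian vector. Let $G=N^{-1/2}(g_{zx})$, where the $g_{zx}$ are independent standard complex Gaussians.
(A related description of random oracles by bosons appears in \cite{bos25}.)

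\begin{lemma}\label{lemma:order}
In the positive semidefinite order, $\rho(W)\preceq\rho(\tilde W)$, $\rho_0\preceq\rho(\tilde W)$, and
$\rho_0\preceq\rho(G)$.
\end{lemma}
\begin{proof}
Distinct monomials in independent uniform phases and standard complex Gaussians are orthogonal. Hence a
vector-valued polynomial $\Psi=\sum_m m\,v_m$, with the sum over monomials, satisfies
$\avg\Psi\Psi^\ast=\sum_m\avg|m|^2\,v_mv_m^\ast$. Moreover $\avg|m|^2\ge1$, with equality if $m$ involves only phases.
This gives the first and the third inequalities.

For the second, note that $\hat\xi$ is again a standard Gaussian vector, and expand in $\alpha,\beta,\hat\xi$. By
\eqref{eq:entries}, $N^{t/2}\tilde W^R$ is the monomial that records the three multisets $\{x\}$, $\{z\}$, and
$\{x+z\}$, where $(x,z)\in R$. It suffices to show that if $R\in\cS$, then no other multiset $R'$ gives the same
monomial. Order $R$ so that \eqref{eq:sep} holds. The multiset $R'$ contains a pair with sum $x_t+z_t$, and this pair has
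the form $(x_i,z_l)$. By \eqref{eq:sep} we have $l=t$, and so $x_i=x_t$. Remove $(x_t,z_t)$ from both $R$ and $R'$ and
continue by induction.
\end{proof}

\begin{lemma}\label{lemma:trace}
$\tr\rho(\tilde W)\le e^\eta$ and $\tr\rho(G)\le e^\eta$.
\end{lemma}
\begin{proof}
In this proof, norms and inner products include the expectation. On polynomials in standard complex Gaussians
$g_a$, multiplication by $g_a$ is adjoint to the derivative $\partial_a$. Thus
\begin{equation}\label{eq:fock}
  \ip{g_ap}{g_bq}=\delta_{ab}\ip pq+\ip{\partial_bp}{\partial_aq},\qquad \sum_a\|\partial_ap\|^2=s\|p\|^2,
\end{equation}
where the second identity is for $p$ homogeneous of degree $s$. Write $\Psi_s=\sum_xe_x\otimes p_x$.

For $\tilde W$, each $p_x$ is homogeneous of degree $s$ in $\alpha$ and also in $\xi$. Put
$q_y=\sum_xF_{yx}\alpha_xp_x$. Then
$$
  \|\Psi_{s+1}\|^2=\sum_y\|\xi_yq_y\|^2=\|\Psi_s\|^2+\sum_y\|\partial_yq_y\|^2,
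$$
where $\partial_y=\partial/\partial\xi_y$. A monomial of degree $s+1$ in $\alpha$ occurs in $\alpha_x\partial_yp_x$ for at most
$s+1$ values of $x$. By the Cauchy--Schwarz inequality,
$\|\partial_yq_y\|^2\le\frac{s+1}N\sum_x\|\partial_yp_x\|^2$. Summing on $y$ and using \eqref{eq:fock}, we get
$\|\Psi_{s+1}\|^2\le(1+s(s+1)/N)\|\Psi_s\|^2$.

For $G$, the same identities and the Cauchy--Schwarz inequality give
$$
  \|\Psi_{s+1}\|^2=\|\Psi_s\|^2+\frac1N\sum_{z,x,x'}\ip{\partial_{zx'}p_x}{\partial_{zx}p_{x'}}
  \le\Big(1+\frac sN\Big)\|\Psi_s\|^2 .
$$
It remains to multiply these estimates over $s=0,\dots,t-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
We may assume that $\eta\le1$. The trace norm of a positive semidefinite matrix equals its trace. Passing from
$\rho(W)$ through $\rho(\tilde W)$ and $\rho_0$ to $\rho(G)$, we obtain from the three lemmas
$$
  \|\rho(W)-\rho(G)\|_1\le3(e^\eta-1)+2\eta\le8\eta .
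$$
We finish with an invariance argument, as in \cite{ma25}. For a fixed unitary $V$, apply the last bound to the
algorithm with unitaries $A_s(V\otimes I)$. Since $VG$ has the same distribution as $G$, we get
$\|\rho(VW)-\rho(G)\|_1\le8\eta$. Now average over a Haar-distributed $V$, which makes $VW$ Haar distributed. The
final states for $W$ and for a Haar oracle are thus within $16\eta$ in trace norm. The advantage is at most half of
this, and $8\eta\le3t^3/N$.
\end{proof}

The next proposition shows the limits of this theorem.

\begin{proposition}\label{prop:attack}
{\rm(a)} Two queries to $D_1FD_0$ give advantage $1/2-O(1/N)$.

{\rm(b)} Two queries to $D_2FD_1FD_0$ and one query to its inverse give advantage $1/2-O(1/N)$.
\end{proposition}
\begin{proof}
(a) Fix $x\ne0$ and let $Z=\diag(\chi(z,x))_z$. For $W=D_1FD_0$ the vectors $We_x$ and $ZWe_0$ are proportional, so
they pass the swap test with certainty. For a Haar matrix, $We_x$ is uniform on the unit sphere orthogonal to $We_0$.
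The expected squared overlap is then at most $1/(N-1)$.

(b) Apply $W$, $W^\ast$, $W$ in turn to $e_0$, copying the register in the standard basis after each of the first two
queries. The result is
$$
  \Psi=\sum_{z,x,u}W_{z0}\overline W_{zx}W_{ux}\;e_z\otimes e_x\otimes e_u .
$$
Let $Q$ be the operator induced by the involution $(z,x,u)\mapsto(z',x',u)$, where $z'=u+x$ and $x'=z-u$. Measure $Q$.
By \eqref{eq:entries} the amplitudes of $\Psi$ equal
$N^{-3/2}\alpha_0\beta_u\hat\xi_z\overline{\hat\xi_{z+x}}\hat\xi_{u+x}$, so $Q\Psi=\Psi$.

For a Haar matrix, $\avg\ip{Q\Psi}{\Psi}$ is the sum of the $N^3$ terms
$\avg\, W_{z0}\overline W_{zx}W_{ux}\overline W_{z'0}W_{z'x'}\overline W_{ux'}$. Each is $O(N^{-3})$ by H\"older's inequality.
In all but $O(N^2)$ terms, the rows $z,z',u$ are distinct and so are the columns $0,x,x'$. By symmetry these terms have
a common value $c$. Take one of them and sum over $z$ alone, keeping the other indices fixed. The sum is zero because
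columns $0$ and $x$ are orthogonal, so $(N-2)c=O(N^{-3})$. Hence $\avg\ip{Q\Psi}\Psi=O(1/N)$.
\end{proof}

\section{The decay property and strong designs}\label{sec:design}
From now on the matrices $U_l\in\cG$ are arbitrary, and we treat the complex and real cases together.

\begin{theorem}\label{thm:design}
Suppose that $U_1,\dots,U_L$ have the $(t,\gamma)$-decay property and that $\epsilon:=2tN^3\gamma^L\le1$. Then the
product \eqref{eq:W} is a strong $(t,\epsilon)$-design.
\end{theorem}

The proof follows the Fourier method for random walks on groups \cite{dia81}, in which each irreducible
representation is weighed against its own dimension. Let $\Lambda$ be the set of classes of nontrivial irreducible unitary
representations of $\cG$ that occur in $g^{\otimes a}\otimes\bar g^{\otimes b}$ for some $a+b\le2t$. Denote by $d_\lambda$
the dimension of $\lambda\in\Lambda$.

\begin{lemma}\label{lemma:fourier}
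Any random matrix $W\in\cG$ satisfies \eqref{eq:design} with
$\epsilon=\sum_{\lambda\in\Lambda}d_\lambda\|\avg\lambda(W)\|_1$.
\end{lemma}
\begin{proof}
The function $p=|f|^2$ is a polynomial of degree at most $2t$. It is therefore a linear combination of a constant and
of matrix coefficients of representations in $\Lambda$. By Schur orthogonality,
$$
  p(g)=\int_\cG p+\sum_{\lambda\in\Lambda}d_\lambda\int_\cG p(h)\tr\big(\lambda(h)^\ast\lambda(g)\big)\,dh .
$$
Put $g=W$ and take the expectation. The claim follows because $p\ge0$ and
$|\tr(\lambda(h)^\ast\avg\lambda(W))|\le\|\avg\lambda(W)\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:design}]
Let $P_\lambda=\avg\lambda(D_0)$. This is the orthogonal projection on the vectors fixed by $\cT$; denote its rank by
$r_\lambda$. By independence,
$$
  \avg\lambda(W)=\big(P_\lambda\lambda(U_L)P_\lambda\big)\cdots\big(P_\lambda\lambda(U_1)P_\lambda\big).
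$$
Only the representations with $r_\lambda>0$ contribute. Suppose that such a $\lambda$ occurs in
$g^{\otimes a}\otimes\bar g^{\otimes b}$. Since $\cT$ contains the scalar matrices of $\cG$, we have $a=b$ in the complex case,
and $a+b$ is even in the real case. Either way, $\lambda$ occurs in $\cH_j$ for some $1\le j\le t$.

Call the least such $j$ the {\em level} of $\lambda$, and realize $\lambda$ on a subspace of $\cH_j$. By Schur's lemma every
contraction $\cH_j\to\cH_{j-1}$ vanishes on this subspace. So the range of $P_\lambda$ consists of balanced traceless
tensors, and the decay property gives
$$
  \|\avg\lambda(W)\|_1\le r_\lambda\gamma^{jL}.
$$

A balanced tensor is supported on words whose slots can be matched into pairs carrying equal letters. There are at most
$(2j-1)!!\,N^j\le(jN)^j$ such words. Inequivalent representations occupy orthogonal subspaces, so the ranks $r_\lambda$ at
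level $j$ add up to at most $(tN)^j$. Also $d_\lambda\le N^{2j}$. We conclude that
$$
  \sum_{\lambda\in\Lambda}d_\lambda\|\avg\lambda(W)\|_1\le\sum_{j=1}^t(tN^3\gamma^L)^j\le2tN^3\gamma^L,
$$
and Lemma \ref{lemma:fourier} completes the proof.
\end{proof}

\section{Sufficient conditions for the decay property}\label{sec:coh}
Here we show that the rate of decay is set by the squared coherences, with the largest coherence entering only as a
correction. Combined with Theorem \ref{thm:design}, the next result proves Theorem \ref{thm:main}.

\begin{theorem}\label{thm:decay}
Let $U\in\cG$ have coherence parameters $\mu$ and $\theta$. Then for every $j\ge1$ and all balanced traceless
$\varphi,\psi\in\cH_j$,
$$
  |\ip\varphi{\pi_j(U)\psi}|\le\big(\theta+7\sqrt{j\mu}\big)^j\|\varphi\|\,\|\psi\| .
$$
In particular, $U$ has the $(t,\theta+7\sqrt{t\mu})$-decay property.
\end{theorem}

The bound is trivial if $49j\mu\ge1$, so assume the opposite. Since $\mu\ge N^{-1/2}$, we then have
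\begin{equation}\label{eq:range}
  2j\mu\le1\quad\text{and}\quad 3j\le N .
\end{equation}

We begin with some notation. A {\em matching} is a partition $\sigma$ of the $2j$ slots into $j$ admissible pairs. A
labeling $x\in[N]^\sigma$ of these pairs defines a word $w(\sigma,x)$, in which both slots of a pair carry its label. A tensor
is balanced exactly when it is supported on words of this form.

For any finite list $x$ of labels, let $m_v$ be the multiplicity of $v\in[N]$ in it. Put
$$
  \kappa(x)=\prod_v m_v!\quad\text{(complex case)},\qquad \kappa(x)=\prod_v(2m_v-1)!!\quad\text{(real case)}.
$$
The word $w(\sigma,x)$ arises from exactly $\kappa(x)$ matchings. Appending a label $v$ to a list leaves $\kappa$ unchanged if
$m_v=0$. Otherwise it multiplies $\kappa$ by a factor between $1$ and $3m_v$.

Given a balanced tensor $\psi$, define
$$
  g_\sigma(x)=\psi(w(\sigma,x)),\qquad c_\sigma(x)=\frac{g_\sigma(x)}{\kappa(x)},\qquad
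  a_\sigma=\Big(\sum_x\frac{|g_\sigma(x)|^2}{\kappa(x)}\Big)^{1/2}.
$$
Then
\begin{equation}\label{eq:dec}
  \psi=\sum_\sigma\sum_xc_\sigma(x)\,e_{w(\sigma,x)},\qquad \sum_\sigma a_\sigma^2=\|\psi\|^2,\qquad \|c_\sigma\|\le a_\sigma .
\end{equation}

If $\psi$ is traceless, then $g_\sigma$ has mean zero in each variable. The function $c_\sigma$ loses this property because
of repeated labels. Our first lemma shows that the loss is small, since random labels seldom repeat. For a set of pairs
$S\subseteq\sigma$, let $J_S$ be the operator that averages over the variables $x_i$, $i\in S$.

\begin{lemma}\label{lemma:avg}
If $\psi$ is balanced and traceless, then $\|J_Sc_\sigma\|\le(4\sqrt{j\mu})^{|S|}a_\sigma$ for all $S\subseteq\sigma$.
\end{lemma}
\begin{proof}
Let $s=|S|$. Fix the list $x'$ of labels outside $S$, and let $\avg$ refer to independent uniform labels on $S$. For
$T\subseteq S$ put $h_T=\kappa(x_T,x')/\kappa(x')\ge1$, and let
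$$
  u=\sum_{T\subseteq S}\frac{(-1)^{s-|T|}}{h_T}.
$$
If $T\ne S$, then $h_T$ does not depend on one of the variables in $S$, so $\avg[g_\sigma/h_T]=0$. Consequently
$$
  J_Sc_\sigma=\frac{\avg[g_\sigma/h_S]}{\kappa(x')}=\frac{\avg[g_\sigma u]}{\kappa(x')}.
$$
Using the Cauchy--Schwarz inequality and $\kappa(x')\ge1$, we get
\begin{equation}\label{eq:cs}
  |J_Sc_\sigma|^2\le\avg\Big[\frac{|g_\sigma(x)|^2}{\kappa(x)}\Big]\;\avg[h_Su^2].
\end{equation}

Let us bound the last factor. Clearly $|u|\le2^s$. If for some $i\in S$ the label $x_i$ occurs only once in $x$, then
$h_{T\cup\{i\}}=h_T$ for all $T$, and $u=0$. Reveal the labels on $S$ one at a time. Call a step a {\em repeat} if its label has
already appeared, either in $x'$ or at an earlier step. If $u\ne0$, then every step that is not a repeat is followed by a
repeat with the same label. So at least $s/2$ steps are repeats.

The number $h_S$ is the product of the factors by which $\kappa$ grows at each step. A step that is not a repeat has factor
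$1$. Given the past, the expected value of the factor times the indicator of a repeat is at most
$\sum_v3m_v/N\le3j/N$. There are at most $2^s$ choices for the set of repeats, so by \eqref{eq:range},
$$
  \avg[h_Su^2]\le4^s\,2^s\,(3j/N)^{s/2}\le(16j\mu)^s .
$$
In the last step we used $N^{-1/2}\le\mu$. Substitute this in \eqref{eq:cs} and sum over all labelings.
\end{proof}

The second lemma deals with the places where two matchings differ. Its proof reads a sum over a graph as a composition
of operators, in the manner of Mingo and Speicher \cite{min12}.

\begin{lemma}\label{lemma:cycle}
Let $r\ge2$ and $V^{(i)},\tilde V^{(i)}\in\{U,\overline U\}$. Consider the $N^r\times N^r$ matrix
$$
  K_{y,x}=\prod_{i=1}^rV^{(i)}_{y_ix_i}\tilde V^{(i)}_{y_{i+1}x_i},\qquad\text{where } y_{r+1}=y_1 .
$$
Then $\|K\|\le\mu^{r-1}$.
\end{lemma}
\begin{proof}
Start with registers $x_1,\dots,x_r$ and perform the following operations.
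\begin{enumerate}
\item Append a register $y_1$ with amplitude $V^{(1)}_{y_1x_1}$. This is an isometry, because the columns of $U$ are unit
vectors.
\item For $i=1,\dots,r-1$, apply the unitary $\tilde V^{(i)}$ to the register $x_i$ and rename it $y_{i+1}$. Then multiply by
$V^{(i+1)}_{y_{i+1}x_{i+1}}$, which is a diagonal operator of norm at most $\mu$.
\item Sum out $x_r$ against $\tilde V^{(r)}_{y_1x_r}$. This is the adjoint of an isometry, because the rows of $U$ are unit
vectors.
\end{enumerate}
The composition of these operations is $K$.
\end{proof}

For matchings $\sigma$ and $\tau$, form a bipartite multigraph with the pairs of $\sigma$ on one side and the pairs of $\tau$ on the
other. Each slot gives an edge between the two pairs that contain it. All degrees equal two. A pair common to $\sigma$ and
$\tau$ gives a double edge, and the remaining components are cycles of length at least four. Let $d=d(\sigma,\tau)=|\sigma\setminus\tau|$,
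and let $\ell=\ell(\sigma,\tau)$ be the number of these longer cycles. Note that $\ell\le d/2$.

\begin{lemma}\label{lemma:count}
For every matching $\sigma$ and every $0\le d\le j$,
$$
  \sum_{\tau:\,d(\sigma,\tau)=d}\mu^{d-\ell(\sigma,\tau)}\le\binom jd(8j\mu)^{d/2}.
$$
\end{lemma}
\begin{proof}
There are $\binom jd$ choices of $\sigma\setminus\tau$; fix one. Give each pairing of its $2d$ slots, admissible or not, the
weight $z^c$, where $c$ is the number of components it forms with the $d$ fixed pairs. The total weight is
$z(z+2)\cdots(z+2d-2)$. Indeed, the first slot is either joined to its partner in $\sigma$, which closes a component, or to one
of the $2d-2$ other slots, which merges two fixed pairs into one. In both cases we are left with the same problem for $d-1$.

Take $z=2j$, so that the total weight is at most $(4j)^d$. By \eqref{eq:range} and $\ell\le d/2$,
$$
  \mu^{d-\ell}=\mu^d(2j)^\ell(2j\mu)^{-\ell}\le\mu^d(2j\mu)^{-d/2}(2j)^\ell .
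$$
The sum over $\tau$ is thus at most $(4j\mu)^d(2j\mu)^{-d/2}=(8j\mu)^{d/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Decompose $\psi$ as in \eqref{eq:dec}, and let $c'_\tau,a'_\tau$ be the corresponding quantities for $\varphi$. Then
$$
  \ip\varphi{\pi_j(U)\psi}=\sum_{\sigma,\tau}\ip{c'_\tau}{K^{\tau\sigma}c_\sigma},\qquad
  K^{\tau\sigma}_{y,x}=\pi_j(U)_{w(\tau,y),\,w(\sigma,x)} .
$$
An entry of $K^{\tau\sigma}$ is a product of entries of $U$ or $\overline U$, one for each edge of the multigraph of $\sigma$ and
$\tau$. So $K^{\tau\sigma}$ is a tensor product over the components. A common pair is admissible, and therefore contributes the
matrix $B$. A cycle through $r\ge2$ pairs of $\sigma$ contributes a matrix of the form considered in Lemma \ref{lemma:cycle}.
Hence
$$
  \|K^{\tau\sigma}c_\sigma\|\le\mu^{d-\ell}\,\|B^{\otimes(\sigma\cap\tau)}c_\sigma\|,
$$
where $B$ acts on each of the $j-d$ variables in $\sigma\cap\tau$. Write $B=J+(B-J)$ in each factor and expand. Lemma
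\ref{lemma:avg} gives
$$
  \|B^{\otimes(\sigma\cap\tau)}c_\sigma\|\le\sum_{S\subseteq\sigma\cap\tau}\theta^{j-d-|S|}\|J_Sc_\sigma\|
  \le\big(\theta+4\sqrt{j\mu}\big)^{j-d}a_\sigma .
$$
We have shown that
$$
  |\ip\varphi{\pi_j(U)\psi}|\le\sum_{\sigma,\tau}a'_\tau M_{\tau\sigma}a_\sigma,\qquad
  M_{\tau\sigma}=\big(\theta+4\sqrt{j\mu}\big)^{j-d}\mu^{d-\ell}.
$$
The matrix $M$ is symmetric and nonnegative, so its norm is at most its largest row sum. By Lemma \ref{lemma:count},
$$
  \|M\|\le\sum_{d=0}^j\binom jd\big(\theta+4\sqrt{j\mu}\big)^{j-d}(8j\mu)^{d/2}\le\big(\theta+7\sqrt{j\mu}\big)^j .
$$
Since $\sum a_\sigma^2=\|\psi\|^2$ and $\sum(a'_\tau)^2=\|\varphi\|^2$, the theorem follows.
\end{proof}

\section{Examples and extensions}\label{sec:ex}
If $f$ has degree at most $t$, then $|f(W)|^2$ has degree at most $2t$ in the entries of each $D_l$ and their conjugates.
Therefore, in the complex case, all the results above remain valid if the matrices $D_l$ are independent and the entries of each
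are $2t$-wise independent uniform $q$th roots of unity, where $q>2t$. We use this remark in both corollaries below.

\subsection{The conjecture of Ji, Liu, and Song}
Quantum-secure pseudorandom functions exist if quantum-secure one-way functions do \cite{zha12}.

\begin{corollary}\label{cor:jls}
Let $f_k$ be a quantum-secure pseudorandom function. The family \eqref{eq:JLS} is a PRU for $r=3$ and a strong PRU for $r=14$.
It is not a PRU for $r=2$, and it is not a strong PRU for $r=3$.
\end{corollary}
\begin{proof}
A query of any of the allowed kinds can be simulated with two queries to each of the $r$ functions. Replacing these functions
with truly random ones thus changes the acceptance probability of an efficient algorithm by a negligible amount. The rightmost
factor $H$ can be absorbed in the algorithm. We are left with the product \eqref{eq:W} for $L=r-1$ and $U_l=H$, with $N$th roots of
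unity as phases. The number of queries $t$ is polynomial in $n$, so $N>2t$ for large $n$.

For $r=3$ the advantage is at most $3t^3/N$ by Theorem \ref{thm:three}. For $r=14$, Theorem \ref{thm:main} with $\theta=0$ and
$\mu=N^{-1/2}$ bounds it by $2\cdot7^{13}t^{15/2}N^{-1/4}$. Both bounds are negligible. The negative claims follow from Proposition
\ref{prop:attack}, whose tests are efficient and accept for every choice of the phases.
\end{proof}
Thus three is the exact number of rounds for the original conjecture. For strong security we have not determined the exact
number; it lies between $4$ and $14$.

\subsection{Examples of incoherent matrices}
Table \ref{table} lists several matrices covered by Theorem \ref{thm:main}.

\emph{Conference matrices.} A normalized conference matrix has zero diagonal and all other entries of modulus $(N-1)^{-1/2}$.
Here $B=(NJ-I)/(N-1)$.

\emph{The Hartley transform.} Its entries are $N^{-1/2}(\cos+\sin)(2\pi xy/N)$. The matrix $B-J$ has entries
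$N^{-1}\sin(4\pi xy/N)$, and $\|(e^{4\pi ixy/N})\|\le\sqrt{2N}$.

\emph{One layer of single-qubit gates.} Let $U=R^{\otimes n}$, where $R$ is a $2\times2$ unitary with $|R_{01}|^2=p$ for a fixed
$0<p\le1/2$. Then $B$ is the transition matrix of $n$ uses of a binary symmetric channel.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|ccc|}
\hline
Matrix & $\mu$ & $\theta$ & $L$\\
\hline
Any real or complex Hadamard & $N^{-1/2}$ & $0$ & $13$\\
Conference & $(N-1)^{-1/2}$ & $1/(N-1)$ & $13$\\
Hartley & $\le\sqrt{2/N}$ & $\le\sqrt{2/N}$ & $13$\\
$R^{\otimes n}$ & $(1-p)^{n/2}$ & $1-2p$ & $\lceil4n/p\rceil$\\
\hline
\end{tabular}
\end{center}
\caption{Values of $L$ that give strong designs with error at most $N^{-1/4+o(1)}$ for $t=N^{o(1)}$.}\label{table}
\end{table}

The dependence on $\theta$ in Theorem \ref{thm:main} is of the right order. Suppose that all the $U_l$ equal $U$ and that $B$ is
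symmetric. Then $\avg|W_{zx}|^2=(B^L)_{zx}$. In a strong $(1,\epsilon)$-design every entry of $B^L-J$ has modulus at most
$\epsilon/N$, which forces $\theta^L=\|B^L-J\|\le\epsilon$.

\subsection{Designs of logarithmic depth}
We consider circuits of two-qubit gates with no restriction on the geometry. Ancillas start and end in the zero state.

\begin{corollary}\label{cor:depth}
Fix $0<a<1/2$. For all large $n$ and all $t\le2^{(1/2-a)n}$ there is a strong $(t,2^{-n})$-design on $n$ qubits that uses
$O(nt)$ random bits and is implemented by circuits of depth $O(\log nt)$ and size polynomial in $nt$.
\end{corollary}
\begin{proof}
Take $U_l=H$ and $L=\lceil10/a\rceil$. Then $7\sqrt{t\mu}\le7N^{-a/2}$, and the error in Theorem \ref{thm:main} is at most
$2\cdot7^LN^{-3/2}\le1/N$.

Let $q=2^b$ be the least power of two that exceeds $2t$. For each $D_l$ choose a uniformly random polynomial of degree less than
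$2t$ over ${\mathbb F}_{2^n}$. The first $b$ bits of its value at $x$ specify the $q$th root of unity in position $x$. These phases
are uniform and $2t$-wise independent.

To evaluate the polynomial, regard $x$ as a polynomial with $0/1$ coefficients and substitute the integer $2^{2tn}$ for its variable.
The first $2t$ powers of the resulting integer can be computed by Boolean circuits of depth $O(\log nt)$ \cite{bea86}. The parities of
their digits in base $2^{2tn}$ are the coefficients of the powers of $x$ before reduction. The required value is a fixed
${\mathbb F}_2$-linear function of these bits. Each output bit is therefore given by a formula of depth $O(\log nt)$ and polynomial size.
Copy the input with trees of CNOT gates, evaluate the formulas reversibly, apply $b$ single-qubit phase gates, and uncompute.
\end{proof}

For ordinary relative-error designs the dependence on $n$ can be reduced further. Cut the qubits into patches of
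$m\ge\log_2(nt^2/\epsilon)$ qubits each. By Theorem 1 of \cite{sch25a}, independent $t$-designs of relative error $\epsilon/n$, applied
to neighboring pairs of patches in two staggered layers, form a $t$-design of relative error $\epsilon$. If the patches can be chosen with
$m=\Theta(\log(nt/\epsilon))$, then Corollary \ref{cor:depth} on $2m$ qubits gives total depth $O(\log t+\log\log(n/\epsilon))$.

Finally, our estimates give nothing once $t$ reaches the order of $\sqrt N$. We do not know whether a bounded number of rounds still
produces designs beyond that point.

\end{document}
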